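\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{vanishing}[theorem]{Vanishing lemma}
\newtheorem{factorization}[theorem]{Factorization theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\A}{\mathscr A}
\newcommand{\Hs}{\mathscr H}
\newcommand{\K}{\mathscr K}
\newcommand{\Pol}{\mathscr P}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The KdV flow on $C^*$-algebras]{Factorization over Hilbert $C^*$-modules\\ and the KdV flow on $C^*$-algebras}
\author{Claude}
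\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a factorization theorem of Birkhoff type with coefficients in a unital $C^*$-algebra $\A$ carrying a one-parameter group of automorphisms. It implies that the whole noncommutative Korteweg--de Vries hierarchy has a unique global flow on the smooth self-adjoint elements of $\A$. No trace, smallness or spectral hypothesis is needed. Every derivative of every solution is $O(|t|^\varepsilon)$ in norm for each $\varepsilon>0$, with constants independent of $\A$. This rate cannot be improved.
\end{abstract}

\maketitle

\section{Introduction}

Fix a unital $C^*$-algebra $\A$ and a point-norm continuous action $\alpha$ of $\R$ on $\A$, with generator $u\mapsto u'$. The smooth elements form a Fr\'echet algebra $\A^\infty$ with norms $\|u\|_n=\max_{j\le n}\|u^{(j)}\|$. Its self-adjoint part is $\A^\infty_{\sa}$. We write $u(x)=\alpha_x(u)$. The additive group of real odd polynomials in a variable $k$ is denoted by $\Pol$, and $\Pol_N$ consists of those of degree at most $N$.

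For $q\in\A^\infty$ put $L=\partial^2-q$. As a formal pseudodifferential operator, $L$ has a unique square root $L^{1/2}=\partial+\cdots$. For $p\in\Pol$ let $B_p$ be the differential part of $p(L^{1/2})$. The commutator $[L,B_p]$ has order zero, and the \emph{KdV hierarchy} consists of the equations
\begin{equation}\label{hier}
q_t=[L,B_p],\qquad\text{that is,}\qquad L_t=[B_p,L].
\end{equation}
For $p=k$ this is $q_t=q'$. For $p=-4k^3$ it is the KdV equation
\begin{equation}\label{kdv}
q_t=-q'''+3(qq'+q'q).
\end{equation}
By a \emph{solution} we mean one of class $C^1$ from an interval into $\A^\infty_{\sa}$.

\begin{theorem}\label{main}
{\rm (i)} There is an action $S$ of $\Pol$ on $\A^\infty_{\sa}$ such that, on every interval containing $0$, the map $t\mapsto S(tp)u$ is the only solution of \eqref{hier} with $q(0)=u$. The action is continuous on each $\Pol_N\times\A^\infty_{\sa}$ and commutes with equivariant unital $*$-homomorphisms.

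{\rm (ii)} Given $p\in\Pol$, $j\ge0$ and $\varepsilon>0$, there is an $n$ such that
$$\|S(tp)u\|_j\le C(1+|t|)^\varepsilon\qquad(t\in\R),$$
where $C$ depends only on $p$, $j$, $\varepsilon$ and an upper bound for $\|u\|_n$.
\end{theorem}

Segal and Wilson \cite{SW} obtained solutions of KdV from the restricted Grassmannian of a Hilbert space. Zhang \cite{Zh} described the factorizations and homotopy groups of the restricted general linear group of the standard Hilbert module over any $\A$, and closed with the hope that this theory would bear on KdV. Baker functions over Hilbert modules were later studied by Dupr\'e, Glazebrook and Previato \cite{DGP}. Theorem \ref{main} solves the initial value problem in this generality.

The closest results concern real-valued functions on the line. Kotani \cite{Ko} moved the Segal--Wilson construction to unbounded contours by means of Weyl functions, and so treated smooth ergodic data; see also \cite{KKZ}. Chapouto, Killip and Vi\c san \cite{CKV} proved uniqueness of bounded solutions. Wang \cite{Wa} recently proved that \eqref{kdv} is globally well posed for real data with all derivatives bounded, and that smooth almost periodicity persists. Thus the scalar case of (i) for \eqref{kdv} is known. These existence proofs use Fredholm determinants or conserved integrals, and a general $C^*$-algebra has neither. For noncommutative $\A$ we know of no earlier general existence theorem, even for short times.

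\section{Weyl functions}

We always write $z=k^2$ and $f^\sharp(k)=f(\bar k)^*$. For $u\in\A^\infty_{\sa}$ the Riccati equation $m'+m^2=u+k^2$ has a unique formal solution $\hat m=k+\sum_{j\ge1}c_jk^{-j}$, namely
\begin{equation}\label{rec}
2c_1=u,\qquad 2c_{j+1}=-c_j'-\sum_{i+l=j}c_ic_l.
\end{equation}
The $c_j$ are self-adjoint. Put $m_n=k+\sum_{j\le n}c_jk^{-j}$.

We recall one formal fact. Reducing $B_p$ modulo $L-z$ gives polynomials $\beta(z),\gamma(z)$, whose coefficients are differential polynomials in the potential, such that $B_py=\beta y_x+\gamma y$ whenever $Ly=zy$. Then
\begin{equation}\label{formal}
\beta\hat m+\gamma=p(k)+O(k^{-1}).
\end{equation}
Indeed, successive integrations produce a formal solution $\psi=(1+\sum w_j(x)k^{-j})e^{xk}$ of $L\psi=k^2\psi$, and $\psi_x\psi^{-1}=\hat m$. The operator $1+\sum w_j\partial^{-j}$ conjugates $\partial^2$ to $L$. Hence $p(L^{1/2})\psi=p(k)\psi$, and the part of negative order contributes $O(k^{-1})e^{xk}$.

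For $N\ge1$ and $R\ge3$ define the \emph{horn} and its exterior by
$$Z_N=\{k:|\Im k|>1,\ |\Re k|<|\Im k|^{-N}\},\qquad \Omega_{N,R}=\{|k|\ge R\}\setminus Z_N.$$

\begin{lemma}\label{weyl}
Let $u\in\A^\infty_{\sa}$ and $N\ge1$. There are an $R$ and a holomorphic function $m=m_u:\Omega_{N,R}\to\A$ with the following properties.

{\rm (i)} $m^\sharp=m$, and $m=m_n+O(k^{-n-1})$ for every $n$.

{\rm (ii)} The solution $y(x,k)$ of $y_x=\alpha_x(m)y$, $y(0,k)=1$, satisfies $y_{xx}=(u(x)+z)y$. It decays exponentially as $x\to-\infty$ if $\Re k>0$, and as $x\to+\infty$ if $\Re k<0$.

The number $R$ and each implied constant depend only on $N$, $n$ and bounds for finitely many derivatives of $u$.
\end{lemma}

\begin{proof}
We treat $\Re k>0$; the other case follows by reversing $x$. Put $\sigma=\min(\Re k,1)\ge|k|^{-N}$, fix $\ell>2N$, and let $|k|$ be large. The error $e=m_\ell'+m_\ell^2-u-k^2$ is $O(k^{-\ell})$. In a faithful representation of $\A$, every vector solution of $f_x=\alpha_x(m_\ell)f$ satisfies
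\begin{equation}\label{decay}
\|f(x)\|\le2e^{-\sigma(x_1-x)/2}\|f(x_1)\|\qquad(x\le x_1).
\end{equation}
If $\Re k\ge1$, this holds because $\Re m_\ell\ge\frac12$. Otherwise put $\omega=\Im m_\ell/\Im k=1+O(k^{-2})$. The imaginary part of the Riccati equation gives
$$\omega'+m_\ell^*\omega+\omega m_\ell=2\Re k+O(k^{-\ell-1})\ge\sigma\omega .$$
So $e^{-\sigma x}\langle\alpha_x(\omega)f,f\rangle$ is nondecreasing, which proves \eqref{decay}.

Let $U_x=\alpha_x(m_\ell)U$ and $U(0)=1$. Then $U^\sharp_x=U^\sharp\alpha_x(m_\ell)$. Hence the map $d\mapsto d'+m_\ell d+dm_\ell$ is inverted by
$$\mathscr I(g)=\int_{-\infty}^0U^\sharp(x)\,\alpha_x(g)\,U(x)\,dx,\qquad\|\mathscr I\|\le4/\sigma .$$
The map $d\mapsto-\mathscr I(e+d^2)$ is a contraction of the ball of radius $\sigma/16$. Its fixed point $d$ is holomorphic in $k$, is $O(k^{N-\ell})$, and satisfies $d^\sharp=d$. Now $m=m_\ell+d$ solves the Riccati equation, and (ii) follows from \eqref{decay} and Gronwall's inequality.

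Take $R^2>\|u\|$. Then $-z$ is not an eigenvalue of the self-adjoint Dirichlet operator $-\partial^2+u(x)$ on a half-line. So (ii) determines $m$, which is therefore independent of $\ell$ and $N$. Letting $\ell$ increase gives (i).
\end{proof}

The last argument also shows that every solution of $f_{xx}=(u(x)+z)f$ which decays exponentially at the same end as $y$ satisfies $f_x=\alpha_x(m)f$.

Enlarge $R$ so that
$$G(k)=G_u(k)=(m(k)-m(-k))^{-1}=(2k)^{-1}(1+O(k^{-2}))$$
exists. Substituting $m(k)=m(-k)+G^{-1}$ shows that
\begin{equation}\label{swap}
m(k)\,G\,m(-k)=m(-k)\,G\,m(k).
\end{equation}
Let $\A$ be represented on a Hilbert space $\Hs$, and let $H=-\partial^2+u(x)$ on $L^2(\R,\Hs)$. For $a,b\in\Hs$ and $k\in\Omega_{N,R}$ with $\Re k>0$ we have
\begin{equation}\label{res}
(H+z)^{-1}(a\delta-b\delta')(x)=
\begin{cases}
y(x,k)\,G\,(a+m(-k)b),&x<0,\\
y(x,-k)\,G\,(a+m(k)b),&x>0,
\end{cases}
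\end{equation}
because by \eqref{swap} the right side jumps by $b$ at $0$ and its derivative jumps by $-a$.

In particular $G(k)=\delta^*(H+k^2)^{-1}\delta$. In a faithful representation we use this formula, and oddness, to define $G(k)$ for all $k$ off the real and imaginary axes. Then
\begin{equation}\label{green}
G^\sharp=G,\qquad \frac{\Im G(k)}{\Im k}\le0,\qquad \|G(k)\|\le1+\frac{1+\|u\|+|z|}{|\Im z|}.
\end{equation}
The last bound follows from the spectral theorem and $\|\delta^*(H+1+\|u\|)^{-1}\delta\|\le\frac12$.

\begin{vanishing}\label{van}
Let $N\ge4$ and $p\in\Pol$, and let $\A$ be represented on $\Hs$. Suppose that $a,b:\C\to\Hs$ are entire, that $a(k^2)$ and $b(k^2)$ are bounded on $Z_N$, and that
$$f(k):=a(k^2)+m(k)b(k^2)=O(e^{p(k)}/k)\qquad\text{on }\Omega_{N,R}.$$
Then $a=b=0$.
\end{vanishing}

\begin{proof}
The function $s(z)=a(z)\delta-b(z)\delta'$ is entire with values in the Sobolev space $W^{-2,2}(\R,\Hs)$. For nonreal $z$ put $y_z=(H+z)^{-1}s(z)$ and
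$$F(z)=\langle y_z(0+),a(\bar z)\rangle+\langle \partial_xy_z(0+),b(\bar z)\rangle .$$
On $\Omega_{N,R}$, formula \eqref{res} gives $F=\langle G(k)f(k),f(-\bar k)\rangle$. Since $|e^{p(k)}e^{p(-\bar k)}|=1$, we get $F=O(|z|^{-3/2})$ there.

For large $k$ in the horn, $\|y_z\|_{L^2}\le C|z|/|\Im z|$. The differential equation on $x>0$ then gives $|F|\le C|z|^2/|\Im z|$. In the $z$-plane, the part of the horn with $r/2\le|z|\le2r$ has area $O(r^{-1/2})$, because $N\ge4$.

We first show that $y_z$ extends to an entire $L^2$-valued function. Let $P_\Lambda$ be the spectral projection of $H$ for $(-\infty,\Lambda]$, so that $HP_\Lambda$ is bounded. Write $s(z)=\sum s_jz^j$ and put $\xi_\Lambda=\sum(-H)^jP_\Lambda s_j$. Then $P_\Lambda\xi_{\Lambda'}=\xi_\Lambda$ for $\Lambda'>\Lambda$, and
$$P_\Lambda s(z)=\xi_\Lambda+(H+z)e_\Lambda(z)$$
with $e_\Lambda$ entire. The function $(1-P_\Lambda)y_z$ is holomorphic for $|z|<\Lambda$ with values in $L^2$. By its differential equation, its restriction to $x>0$ is holomorphic with values in $W^{2,2}$. It follows that
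$$F(z)-\langle(H+z)^{-1}\xi_\Lambda,\xi_\Lambda\rangle$$
extends holomorphically to $|z|<\Lambda$.

Choose a smooth $\eta_0:\R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $\eta(\sigma+i\tau)=(\eta_0(\sigma)+i\tau\eta_0'(\sigma))\eta_0(\tau)$ and $\eta_r(z)=\eta(z/r)$. Then $\db\eta_r$ is supported in $r/2\le|z|\le2r$ and is $O(|\Im z|/r^2)$. For large $r$ and $\Lambda'>2r$, the Cauchy--Pompeiu formula and the bounds on $F$ give
$$\|\xi_\Lambda\|^2\le\langle\eta_0(-H/r)\xi_{\Lambda'},\xi_{\Lambda'}\rangle=-\frac1\pi\iint F\,\db\eta_r\,dA=O(r^{-1/2}).$$
So every $\xi_\Lambda$ vanishes, and $y_z$ is entire.

For $x>0$ put $Y(x,z)=(y_z(x),\partial_xy_z(x))$. This is entire in $z$, and it is bounded for $x>0$ and $|z|\le\rho^2$. Let $\rho$ be large. On the arc $|z|=\rho^2$, $|\arg z|\le\pi/2$, we have $\Re m(-k)\le-\rho/2$, so $\|Y\|\le C_\rho e^{-\rho x/2}$ by \eqref{res}. Seen from the unit disc, this arc has harmonic measure at least $\frac14$. As $\log\|Y\|$ is subharmonic, we obtain for $|z|\le1$
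$$e^{-(1+\|u\|)x}\|Y(0+,z)\|\le\|Y(x,z)\|\le C_\rho e^{-\rho x/8},$$
where the first inequality is Gronwall's. Taking $\rho>8(1+\|u\|)$ gives $Y(0+,z)=0$. The same argument applies on $x<0$. Hence the jumps $b$ and $-a$ vanish on the unit disc, and so everywhere.
\end{proof}

\section{Factorization and the KdV flow}

Fix $u\in\A^\infty_{\sa}$ and $N\ge4$. Let $W$ be the set of functions
$$f(k)=a(k^2)+b(k^2)m(k)\qquad(k\in\Omega_{N,R}),$$
where $a,b:\C\to\A$ are entire and $a(k^2),b(k^2)$ are polynomially bounded on $Z_N$. The pair $(a,b)$ is determined by $f$, since $b=(f(k)-f(-k))G$. The set $W$ is a left $\A[k^2]$-module. It plays the part of a point of the Grassmannian.

\begin{factorization}\label{fact}
For every $p\in\Pol_N$ there is exactly one $\Psi=\Psi(p)\in W$ such that $\varphi=e^{-p}\Psi\to1$ as $k\to\infty$ in $\Omega_{N,R}$. It depends smoothly on $p$, and its derivatives in $p$ lie in $W$. There is a smooth map $w:\Pol_N\to\A$ such that $\varphi-1-w/k$ and each of its derivatives in $p$ are $O(k^{-2})$.
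\end{factorization}

\begin{proof}
\emph{Step 1. A $\db$-equation.} Fix a large $n$, enlarging $R$ if necessary. Let $\chi$ be a smooth function which is $0$ for $|k|\le R$ and $1$ for $|k|\ge2R$. On $|k|\ge R$ let $\theta$ be a smooth function which is $0$ on $Z_{N+1}$ and $1$ off $Z_N$, with $\nabla\theta=O(k^N)$. Both take values in $[0,1]$. Using Lemma \ref{weyl} for $N+1$, define on all of $\C$
$$\mu=k+\chi\,(m_n-k)+\chi\theta\,(m-m_n),\qquad\Delta(k)=\mu(k)-\mu(-k).$$
Then $\mu=m$ on $\Omega_{N,2R}$, and $\|\Delta(k)^{-1}\|\le1/|k|$ for $k\ne0$. The function $v=\Delta^{-1}\db\mu$ is $O(k^{N-n})$. It vanishes near $0$ and on $\Omega_{N,2R}$. Since $p$ is imaginary on the imaginary axis, $e^{\pm p}$ is bounded on $Z_N$, and so on the support of $v$.

Write $\check\varphi(k)=\varphi(-k)$. We claim that a continuous function $\varphi$ on $\C$ satisfies
\begin{equation}\label{dbar}
\db\varphi=(\varphi-e^{-2p}\check\varphi)\,v
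\end{equation}
if and only if $f=e^p\varphi$ has the form $a(k^2)+b(k^2)\mu$ with $a,b$ entire. Equation \eqref{dbar} says that $\db f=b\,\db\mu$, where $b=(f-\check f)\Delta^{-1}$. This proves one direction. Conversely, $\db f=b\,\db\mu$ implies $\db(b\Delta)=b\,\db\Delta$, because $b$ is even. So $b$ and $a=f-b\mu$ are even and holomorphic for $k\neq0$. They are holomorphic at $0$ because $\mu=k$ there. Note that $a$ and $b$ are bounded on $Z_N$ when $\varphi$ is bounded.

Let $\mathscr Cg(k)=\frac1\pi\iint g(\zeta)(k-\zeta)^{-1}dA(\zeta)$, so that $\db\mathscr Cg=g$, and put
$$K\varphi=\mathscr C\big[(\varphi-e^{-2p}\check\varphi)v\big].$$
The identity $(k-\zeta)^{-1}=k^{-1}+\zeta k^{-2}+\zeta^2k^{-2}(k-\zeta)^{-1}$ shows that
\begin{equation}\label{exp}
\mathscr Cg(k)=\frac1{\pi k}\iint g\,dA+O(k^{-2})\qquad\text{if }\|g(\zeta)\|\le C(1+|\zeta|)^{-5}.
\end{equation}

\emph{Step 2. $K$ is a compact module operator.} Let $E=L^2(\C,\lambda\,dA)$, where $\lambda=(1+|k|)^{-4}$. The operator $\mathscr C\lambda$ is compact on $E$. Indeed, the part of its kernel with $|k-\zeta|>\epsilon$ is Hilbert--Schmidt, and the rest has norm $O(\epsilon)$.

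Let $E_\A$ be the completion of $C_c(\C,\A)$ in the norm $\|\iint\varphi\varphi^*\lambda\,dA\|^{1/2}$. This is the standard left Hilbert $\A$-module. Its algebra of compact operators is $\K(E)\otimes\A^{\rm op}$, with $\A^{\rm op}$ acting by right multiplication. Both $v/\lambda$ and $e^{-2p}v/\lambda$ lie in $C_0(\C)\otimes\A$. Hence $K\in\K(E)\otimes\A^{\rm op}$, and $K$ depends norm-continuously on $p$.

Each irreducible representation of $\K(E)\otimes\A^{\rm op}$ acts on a space $E\otimes\Hs'$, where $\Hs'$ is the space of row vectors of a representation of $\A$ on $\Hs$. There $K$ is given by the same formula. Since $1/|k|\in L^{4/3}+L^\infty$, Young's inequality shows that $K$ maps $E\otimes\Hs'$ into $L^4+L^\infty$. H\"older's inequality then shows that $K^2$ maps it into the bounded continuous functions. The bounds do not depend on the representation. Applying them to the rows $\xi\varphi$, $\xi\in\Hs'$, we see that $K^2$ is also bounded from $E_\A$ to $C_b(\C,\A)$.

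\emph{Step 3. $1-K$ is invertible.} Suppose that $1-K$ is not left invertible in the unitization of $\K(E)\otimes\A^{\rm op}$. Then some pure state vanishes on $(1-K)^*(1-K)$. Its GNS representation cannot annihilate $K$, so it is one of those described in Step 2. We obtain a nonzero $\varphi\in E\otimes\Hs'$ with $\varphi=K\varphi$. By Step 2 and \eqref{exp}, $\varphi$ is continuous and $O(1/k)$. By Step 1, $e^p\varphi=a+b\mu$ with row-valued entire $a,b$. Lemma \ref{van}, applied to $a^\sharp$ and $b^\sharp$, gives $\varphi=0$. This contradiction shows that $1-K$ is left invertible for every $p\in\Pol_N$.

Now take $p=0$ and replace $\mu$ by $k+s(\mu-k)$, $0\le s\le1$. A null vector of $1-K$ then gives entire functions $a,b$ tending to $0$ at infinity, so it is zero by Liouville's theorem. For $s=0$ we have $K=0$. Thus for every $p$ a path of left invertible elements joins $1-K$ to $1$. The invertible elements are open and closed among the left invertible ones, so $1-K$ is invertible on $E_\A$. The formula
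$$(1-K)^{-1}=1+K+K^2(1-K)^{-1}$$
shows that it is invertible on $C_b(\C,\A)$ as well.

\emph{Step 4. Conclusion.} Put $\varphi=(1-K)^{-1}1$. By Step 1 and \eqref{exp}, $e^p\varphi$ agrees on $\Omega_{N,2R}$ with an element $\Psi$ of $W$, and $\varphi=1+w/k+O(k^{-2})$.

For uniqueness, let $f=a+bm\in W$ satisfy $e^{-p}f\to0$. The function $\varphi=e^{-p}(a+b\mu)$ solves \eqref{dbar} and is polynomially bounded, with an exponent independent of $n$. If $n$ is large enough, $K\varphi$ is defined, bounded and $O(1/k)$. Then $\varphi-K\varphi$ is a polynomial tending to $0$ along $\R$, so it is zero. Step 3 gives $\varphi=0$.

In particular $\Psi$ does not depend on $n$. Each derivative of $e^{-2p}v$ in $p$ costs a factor $|k|^N$. By increasing $n$ we can therefore make $K$, and so $\varphi\in C_b(\C,\A)$, as often differentiable in $p$ as we wish. The remaining assertions follow from \eqref{exp} and the formulas for $a$ and $b$ in Step 1.
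\end{proof}

We shall use uniqueness in the following form: \emph{an element of $W$ which is $o(e^p)$ is zero.} A subscript $x$ will denote the derivative on $\Pol_N$ in the direction of the polynomial $k$.

\begin{proposition}\label{pot}
Put $q(p)=2w_x(p)$. Then $q$ is a smooth map $\Pol_N\to\A^\infty_{\sa}$ with $q(0)=u$. For $p_0,p\in\Pol_N$, the map $t\mapsto q(p_0+tp)$ solves \eqref{hier}. For nonreal $k\in\Omega_{N,R}$,
\begin{equation}\label{Gq}
G_q(k)=\Psi(k)\,G_u(k)\,\Psi^\sharp(-k)=\Psi(-k)\,G_u(k)\,\Psi^\sharp(k).
\end{equation}
\end{proposition}

\begin{proof}
The element $\Psi_{xx}-(q+z)\Psi=e^p(2k\varphi_x+\varphi_{xx}-q\varphi)$ of $W$ is $O(e^p/k)$. Hence
\begin{equation}\label{schr}
\Psi_{xx}=(q+z)\Psi,
\end{equation}
and the coefficients $a,b$ of $\Psi$ satisfy the same equation.

\emph{Covariance.} The function $y$ of Lemma \ref{weyl} is $e^{xk}(1+O(1/k))$. Both $y$ and $y_x$ lie in $W$, since the fundamental solutions of the Schr\"odinger equation are polynomially bounded for $|\Re k|\le1$. So $\alpha_x(\Psi)y=\alpha_x(a)y+\alpha_x(b)y_x$ lies in $W$, and uniqueness gives
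\begin{equation}\label{cov}
\Psi(p+xk)=\alpha_x(\Psi(p))\,y(x,k).
\end{equation}
Differentiate \eqref{cov} twice in $p$ in the direction $k$, and use \eqref{schr}. As $\Psi$ is invertible for large $k$, we get $q(p+xk)=\alpha_x(q(p))$. Thus $q$ is a smooth map into $\A^\infty$. Since $\Psi(0)=1$, we have $\Psi(xk)=y$ and $q(0)=u$.

\emph{Self-adjointness.} Fix $p$, and write $a(x)$, $b(x)$, $\Psi(x,k)$ for the values at $p+xk$. By \eqref{swap},
\begin{align*}
D(x_1,x_2)&:=a(x_1)b^\sharp(x_2)-b(x_1)a^\sharp(x_2)\\
&=\Psi(x_1,-k)\,G_u(k)\,\Psi^\sharp(x_2,k)-\Psi(x_1,k)\,G_u(k)\,\Psi^\sharp(x_2,-k).
\end{align*}
On the diagonal $x_1=x_2$, the functions $D$, $\partial_1D$, $\partial_2D$ are entire in $z$ and polynomially bounded on the horn. Off the horn they tend to $0$, $-1$, $1$. By Liouville's theorem,
\begin{equation}\label{D}
D=0,\qquad\partial_1D=-1,\qquad\partial_2D=1\qquad(x_1=x_2).
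\end{equation}
Differentiate the last identity along the diagonal. Since $\partial_2^2D=D(q^*+z)=0$ there, we get $\partial_1\partial_2D=0$. Differentiating once more gives
$$0=(q+z)\,\partial_2D+\partial_1D\,(q^*+z)=q-q^*.$$

\emph{The Green function.} By \eqref{cov}, $\Psi(x,k)$ decays at the same end as $y$. So $\Psi_x=m_q\Psi$ for large $k$ off the horn. By \eqref{D} the last two members of \eqref{Gq} are equal, and their common value $F$ satisfies $(m_q(k)-m_q(-k))F=1$. This proves \eqref{Gq} for large $k$. Analytic continuation in each quadrant proves it in general.

\emph{The flow.} Along the line $p_0+tp$ we have $\Psi_t=(p+O(1/k))\Psi$. By \eqref{formal} and Lemma \ref{weyl} for $q$, we also have $B_p\Psi=(\beta m_q+\gamma)\Psi=(p+O(1/k))\Psi$. Both functions lie in $W$, so $\Psi_t=B_p\Psi$. Differentiating $L\Psi=z\Psi$ in $t$ gives $(L_t-[B_p,L])\Psi=0$. The operator in parentheses has order zero, so it vanishes.
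\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(i)}]
Proposition \ref{pot} gives existence. For uniqueness, let $\tilde q(t)$ be any solution on a compact interval with $\tilde q(0)=u$, and take $N\ge\max(4,\deg p)$. Form $L$ and $B_p$ with the potential $\alpha_x(\tilde q(t))$. For the column $Y=(f,f_x)$, the equations $Lf=zf$ and $f_t=B_pf$ read
$$Y_x=\mathscr UY,\qquad Y_t=\mathscr VY.$$
Here $\mathscr U$ and $\mathscr V$ are $2\times2$ matrices, polynomial in $z$ and in the derivatives of the potential. They are bounded in $(x,t)$ for each $z$.

These equations are compatible. Indeed, solve the second at $x=0$ and then the first for each $t$. By \eqref{hier}, $f_t-B_pf$ is annihilated by $L-z$, and it has zero Cauchy data at $x=0$. Let $T(x,t,z)$ be the fundamental solution with $T(0,0,z)=1$. It is entire of finite order in $z$. Let $(a,b)$ be its first row, and put $f=a+bm_u$.

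At $t=0$ we have $f=y$. Since $\mathscr V$ is bounded, $f$ decays at the same end as $y$ for every $t$. So $f_x=\alpha_x(m_{\tilde q(t)})f$ for large $k$ off the horn, uniformly in $t$. By \eqref{formal},
$$f_x=(k+O(1/k))f,\qquad f_t=(p+O(1/k))f,$$
and therefore $f=e^{xk+tp}(1+O(1/k))$. It follows that $b=(f(k)-f(-k))G_u$ and $a=f-bm_u$ are bounded on the boundary of $Z_N$. They have finite order, so they are bounded on $Z_N$ by the Phragm\'en--Lindel\"of principle, with auxiliary factor $e^{-\epsilon\cos k}$. Thus $f\in W$, and $f=\Psi(xk+tp)$ by Theorem \ref{fact}. Now \eqref{schr} gives $\tilde q(t)=q(tp)$.

Put $S(p)u=q(p)$. By uniqueness this does not depend on $N$, and it commutes with equivariant homomorphisms. Uniqueness and Proposition \ref{pot} give $S(p+p_0)=S(p)S(p_0)$. Finally, a convergent sequence in $\A^\infty_{\sa}$ is a smooth element of the $C^*$-algebra of convergent sequences in $\A$. Proposition \ref{pot} for that algebra gives the asserted continuity.
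\end{proof}

In matrix form, with $q=S(p)u$ and $T=T(0,1,z)$, we have obtained the factorization
$$
T(k^2)\begin{pmatrix}1&1\\m_u(k)&m_u(-k)\end{pmatrix}
\begin{pmatrix}e^{-p}&0\\0&e^{p}\end{pmatrix}
=\begin{pmatrix}1&1\\m_q(k)&m_q(-k)\end{pmatrix}
\begin{pmatrix}\varphi(k)&0\\0&\varphi(-k)\end{pmatrix}.
$$
Here $T$ is entire and invertible, and the right side is normalized at infinity.

\section{Growth of solutions}

Theorem \ref{main}(ii) follows from the next theorem on taking $M\ge(j+2)/\varepsilon$ and $r=\max(r_0,|t|^{1/M})$.

\begin{theorem}\label{growth}
Let $p\in\Pol$, $j\ge0$, $M\ge1$ and $q(t)=S(tp)u$. There is an $r_0$ such that
$$\|q^{(i)}(t)\|\le C_i\,r^{i+2}\qquad(i\le j,\ r\ge r_0,\ |t|\le r^M).$$
The constant $C_i$ depends only on $i$. The number $r_0$ depends only on $p$, $j$, $M$ and a bound for $\|u\|_n$, where $n=n(p,j,M)$.
\end{theorem}

\begin{proof}
Choose $J$ so that $\mathscr V$ involves derivatives of order at most $J$. We may assume $j\ge J$. It suffices to prove the estimate at time $t$ under the hypothesis
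\begin{equation}\label{boot}
\|q(s)\|_J\le r^{J+3}\qquad\text{for $s$ between $0$ and $t$.}
\end{equation}
Indeed, for large $r$ this hypothesis holds at $t=0$ and the conclusion strictly improves it, so continuity in $t$ finishes the proof. Below, $r$ is large, and constants have the dependence allowed for $r_0$.

Let $(a,b)$ be the first row of $T(0,t,z)$, so that $\Psi=a+bm_u$. These functions do not depend on $N$. Write $G_t=G_{q(t)}$, and define the entire row
$$h(k)=\big(a(k^2)+kb(k^2),\ a(k^2)-kb(k^2)\big).$$
By \eqref{boot} and Gronwall's inequality there is an integer $\kappa=\kappa(p,M)\ge\max(2,\deg p)$ with the following property. If $\tau\ge r/2$ and $Q=\tau^\kappa$, then
\begin{equation}\label{crude}
\|h(k)\|\le e^{Q},\qquad 1+\|q(t)\|+|k|^2\le Q\qquad(|k-i\tau|\le2).
\end{equation}
The entries of $h(k)$ differ from $\Psi(k)$ and $\Psi(-k)$ by $O(k^{-2})\|h(k)\|$. Adding the two formulas in \eqref{Gq} therefore gives, on $\Omega_{2\kappa+1,R}$,
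\begin{equation}\label{hh}
4k\,G_t(k)=h(k)h(-\bar k)^*+O(k^{-2})\,\|h(k)\|\,\|h(-\bar k)\|.
\end{equation}

\emph{Step 1. A polynomial bound for $h$.} We claim that
\begin{equation}\label{poly}
\|h(k)\|\le CQ^2\qquad(|k-i\tau|\le1/Q).
\end{equation}
Consider $f(\zeta)=h(i(\tau+\zeta))e^{-2Q\zeta^2}$ on the rectangle $|\Re\zeta|\le1$, $|\Im\zeta|\le\frac12$. By \eqref{crude}, its norm is at most $1$ on the vertical sides and at most $e^{3Q/2}$ on the horizontal ones. Let $\Theta$ be the larger of $1$ and $\max_{[-1,1]}\|f\|$. The maximum principle, applied to $fe^{\pm3iQ\zeta}$ on the two halves of the rectangle, gives
\begin{equation}\label{three}
\|f(\zeta)\|\le\Theta\,e^{3Q|\Im\zeta|}.
\end{equation}
So it suffices to show that $\Theta\le CQ^2$.

Suppose that $\Theta=\|f(\zeta_0)\|>1$ with $\zeta_0$ real. Then $|\zeta_0|<\frac34$ by \eqref{crude}. Put $k_0=i(\tau+\zeta_0)$. By \eqref{three}, $\|h(k)\|\le e^7\|h(k_0)\|$ for $|k-k_0|\le1/Q$. Cauchy's estimate gives
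$$h(k_0\pm Q^{-2})=h(k_0)+O(1/Q)\,\|h(k_0)\|.$$
Apply \eqref{hh} at the point $k=k_0+Q^{-2}$ of $\Omega_{2\kappa+1,R}$, and then use \eqref{green} and \eqref{crude}. We find
$$\Theta^2\le\|h(k_0)\|^2\le C\tau\|G_t(k)\|\le CQ^3,$$
which proves \eqref{poly}. The same bound holds near $-i\tau$, since $k\mapsto-k$ interchanges the entries of $h$.

\emph{Step 2. $G_t$ changes little across a thin horn.} Put $\ell_0=j+4$ and $N=5\kappa+2\ell_0+3$. By \eqref{Gq},
$$G_t(k)=(a+b\,m_u(k))\,G_u(k)\,(a^\sharp+m_u(-k)\,b^\sharp).$$
This formula extends $G_t$ holomorphically to all of $\Omega_{N,r/2}$, real points included.

Let $k_\pm=\pm|\tau|^{-N}+i\tau$, $|\tau|\ge r/2$, be opposite points on the sides of $Z_N$. By Lemma \ref{weyl} with $n=N$, each of $m_u(k)$, $m_u(-k)$ and $G_u(k)$ changes by $O(|\tau|^{-N})$ between these points. By \eqref{poly} and Cauchy's estimate, $h$ changes by $O(|\tau|^{3\kappa-N})$. Hence
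\begin{equation}\label{jump}
G_t(k_\pm)=O(|\tau|^{4\kappa}),\qquad G_t(k_+)-G_t(k_-)=O(|\tau|^{5\kappa-N}).
\end{equation}

\emph{Step 3. Positivity.} By Lemma \ref{weyl} for $q(t)$, there is an asymptotic expansion $G_t\sim\sum_{i\ge0}g_ik^{-i-1}$ off $Z_N$, with $g_0=\frac12$. Put $g_i=0$ for $i<0$. For $|\ell|\le\ell_0$, apply Cauchy's theorem to $G_t(k)k^{\ell-1}$ in the two components of $\{r\le|k|\le r'\}\setminus Z_N$, and let $r'\to\infty$. The outer arcs contribute $2\pi i\,g_{\ell-1}$ in the limit, because the omitted arcs have length $O(r'^{-N})$. By \eqref{jump}, the integrands on opposite sides of the horn cancel up to $O(|\tau|^{5\kappa-N+\ell_0})$. Thus
$$I_\ell:=\frac1{2\pi i}\int_{|k|=r,\ k\notin Z_N}G_t(k)k^{\ell-1}\,dk=g_{\ell-1}+O(r^{-\ell_0-2}).$$
For $1\le\ell\le\ell_0$ put
$$\Sigma_\ell=r^{-\ell}I_\ell-r^\ell I_{-\ell}=r^{-\ell}g_{\ell-1}+O(r^{-2}).$$
Since $G_t^\sharp=G_t$,
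$$\Sigma_\ell=\frac2\pi\int\big(-\Im G_t(re^{i\vartheta})\big)\sin\ell\vartheta\,d\vartheta,$$
where the integral is over those $\vartheta\in(0,\pi)$ with $re^{i\vartheta}\notin Z_N$. The first factor is positive by \eqref{green}, and $|\sin\ell\vartheta|\le\ell\sin\vartheta$. So $-\ell\Sigma_1\le\Sigma_\ell\le\ell\Sigma_1$. As $\Sigma_1=(2r)^{-1}+O(r^{-2})$, we conclude for large $r$ that
$$\|g_{\ell-1}\|\le\ell\,r^{\ell-1}\qquad(1\le\ell\le\ell_0).$$

\emph{Step 4. Recovering the derivatives.} Let $c_i$ be the coefficients \eqref{rec} for $q=q(t)$. The formal series $1+\sum_{i\ge1}c_{2i-1}k^{-2i}$ is the inverse of $\sum_{i\ge0}2g_ik^{-i}$. Hence $c_{2i-1}=O(r^{2i})$ for $2i\le j+3$, with constants depending only on $i$.

Give $q^{(l)}$ the weight $l+2$. By \eqref{rec}, $c_{2i+1}$ is $2^{-2i-1}q^{(2i)}$ plus a polynomial in $q,\dots,q^{(2i-2)}$ which is homogeneous of weight $2i+2$. Induction on $i$ now bounds the even derivatives. At each stage Landau's inequality $\|f'\|^2\le4\|f\|\,\|f''\|$ supplies the odd ones.
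\end{proof}

\section{Functions on the line}

Let $\mathscr B$ be a unital $C^*$-algebra, and let $\R$ act by translation on the bounded uniformly continuous functions from $\R$ to $\mathscr B$. The smooth elements form the space $C_b^\infty(\R,\mathscr B)$ of functions with all derivatives bounded.

\begin{corollary}
Every equation \eqref{hier} is globally well posed for self-adjoint data in $C_b^\infty(\R,\mathscr B)$, and $\sup_x\|\partial_x^jq(t,x)\|=O(|t|^\varepsilon)$ as $|t|\to\infty$, for all $j$ and $\varepsilon>0$. For $\mathscr B=M_d(\C)$ the bounds do not depend on $d$. An almost periodic datum stays almost periodic, with the same frequency module.
\end{corollary}

\begin{proof}
Only the last assertion needs comment. By Theorem \ref{main}(i), the solution stays in the translation invariant unital $C^*$-algebra generated by the datum, and the flow is reversible.
\end{proof}

The bound in Theorem \ref{main}(ii) is optimal already for $\mathscr B=\C$.

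\begin{proposition}
Let $\rho:[1,\infty)\to[1,\infty)$ be $O(t^\varepsilon)$ for every $\varepsilon>0$. There is a real $u\in C_b^\infty(\R)$ whose solution of \eqref{kdv} satisfies
$$\limsup_{t\to\infty}\|q(t)\|/\rho(t)=\infty.$$
\end{proposition}

\begin{proof}
Let $X$ be a set of the form $\{f\text{ real}:\|f^{(j)}\|\le M_j\text{ for all }j\}$. It is compact for locally uniform convergence, and $\R$ acts on it by translation. Evaluation at $0$ is a smooth element of $C(X)$. By Theorem \ref{main}(i) for $C(X)$, the number $(S(p)f)(0)$ depends continuously on $f\in X$. Consequently $\|S(p)f\|\le\|S(p)u\|$ whenever $f$ is a local limit of translates of $u$.

Any bounded sequence $(f_j)$ in $C_b^\infty(\R)$ consists of such limits for a single $u$: place longer and longer cutoffs of each $f_j$ on disjoint intervals. It therefore suffices to find real $f_j\in C_b^\infty(\R)$ with $\|f_j\|_j\le1$, and times $t_j\ge j$, such that the solution starting at $f_j$ has norm at least $j\rho(t_j)$ at time $t_j$.

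For small real Schwartz data, the solution of $v_t+v_{xxx}=6v^2v_x$ satisfies $\|v(t)\|_\infty=O(t^{-1/3})$ \cite{HG}. Choose such a $v\ne0$. Its Miura transform $P=v_x+v^2$ is a nonzero Schwartz solution of \eqref{kdv}. By the classical conservation laws, each derivative of $P$ is bounded uniformly in time. Then $v_{xx}$ is bounded as well. The Landau--Kolmogorov inequalities give first $\|P(t)\|=O(t^{-1/6})$ and then $\|P(t)\|_j=O(t^{-1/12})$ for each $j$.

Put $M=12(j+3)$. The function $\lambda^2P(\lambda^M-\lambda^3t,-\lambda x)$ solves \eqref{kdv}. Its initial value $f_j$ has $\|f_j\|_j=O(1/\lambda)$. At $t_j=\lambda^{M-3}$ its norm is $\lambda^2\|P(0)\|$. A sufficiently large $\lambda$ meets all the requirements.
\end{proof}

\begin{remarks}
(i) The $K$-skeleton factorization of \cite{Zh} is governed by an index in $K_0(\A)$. For KdV that index is always zero, and the problem is to show that a Fredholm operator of index zero is invertible. Self-adjointness does this, and it cannot be dropped. For $\nu=1+i$, the function $-2\nu^2\operatorname{sech}^2(\nu x-4\nu^3t)$ solves \eqref{kdv}, is of Schwartz class at $t=0$, and develops a pole in finite time.

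(ii) Theorem \ref{main} applies to any flow on a rotation algebra. It also applies to algebras with no trace, such as a Cuntz algebra with its gauge action. Formal and explicit solutions of KdV in operator algebras have a long history; see Marchenko \cite{M1}.

(iii) The derivation of the equations from uniqueness of the Baker function follows \cite{SW}. The module generated by $1$ and the Weyl function, outside a region narrowing along the imaginary axis, comes from Kotani \cite{Ko}. For $\db$-methods see Beals and Coifman \cite{BC}, and for vanishing lemmas based on positivity see Zhou \cite{Zo}. Here one vanishing lemma, applied in every irreducible representation of $\A$, takes the place of the $\tau$-function. Step 3 in the proof of Theorem \ref{growth} is the classical coefficient estimate for typically real functions. It extends to all smooth data the kind of a priori bound that Marchenko \cite{M2} proved for reflectionless potentials.

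(iv) We have not tried to minimize the number of derivatives of $u$ used in Theorem \ref{main}(ii).
\end{remarks}

\end{document}
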